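\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cost}{\mathsf{cost}}
\newcommand{\err}{\mathsf{err}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Optimal $\varepsilon$-Coresets for Clustering in Doubling Metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the worst-case size of an $\eps$-coreset for $(k,z)$-clustering in metrics of doubling dimension $D$. Our upper and lower bounds match up to a factor that depends only on $z\ge1$. They hold for every $k$, every $D$, and every $\eps$ below a constant depending only on $z$. Earlier bounds matched up to polylogarithmic factors, and only when $D$ is at least of order $\log(1/\eps)$.

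For $k$-median with $k,D\ge2$, the optimal size is
\[
\Theta\bigl(k\,(D+\log\tfrac1\eps)\,\eps^{-2D/(D+2)}\bigr).
\]
This is always $O(kD/\eps^2)$, and it is polynomially smaller than $k/\eps^2$ in any fixed dimension. For $k$-means with $k\ge2$ and $D\ge\log(1/\eps)$, the optimal size is $\Theta(kD\eps^{-2}\log\min\{k,1/\eps\})$, so a logarithmic factor is unavoidable. For $k,D\ge2$, the optimal size is attained by a polynomial-time algorithm that repeatedly moves weight at random within triples of nearby points.

Our upper bounds also hold in $D$-dimensional normed spaces. In the plane, they give coresets of size $O(k\eps^{-1}\log(1/\eps))$ for $k$-median and $k$-means.
\end{abstract}

\section{Introduction}

In the $(k,z)$-clustering problem we are given a metric space $(X,d)$ and a finite set $P\subseteq X$. We seek a set $C\subseteq X$ of $k$ centers that minimizes $\cost(P,C):=\sum_{p\in P}d(p,C)^z$, where $d(p,C):=\min_{c\in C}d(p,c)$. The exponents $z=1$ and $z=2$ give $k$-median and $k$-means. Throughout, $z\ge1$ is fixed.

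\medskip\noindent\textbf{Coresets.}
A coreset is a small weighted summary of $P$ from which the cost of any solution can be estimated.

\begin{definition}
A set $S\subseteq P$ with weights $w:S\to\R_{\ge0}$ is an \emph{$\eps$-coreset} if every set $C\subseteq X$ of $k$ centers satisfies
\[
\sum_{p\in S}w(p)\,d(p,C)^z\in(1\pm\eps)\cdot\cost(P,C).
\]
\end{definition}

\noindent\textbf{Doubling Metrics.}
For an integer $D\ge1$, a metric has \emph{doubling dimension} at most $D$ if each ball is contained in the union of $2^D$ balls of half its radius. Let $N(k,z,D,\eps)$ be the least integer such that every finite set in every such metric has an $\eps$-coreset of at most that size.

Huang, Jiang, Li and Wu~\cite{HJLW18} first bounded $N$, by $\tilde O(k^3D\eps^{-2})$. Cohen-Addad, Saulpic and Schwiegelshohn~\cite{CSS21} obtained $\tilde O(kD\eps^{-\max\{2,z\}})$. Cohen-Addad, Larsen, Saulpic and Schwiegelshohn~\cite{CLSS22} proved $N=\Omega(kD\eps^{-2})$ when $D\gtrsim\log(k/\eps)$. Most recently, building on~\cite{HLW24}, Hu, Huang, Li and Xu~\cite{HHLX26} showed that
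\[
N=\tilde\Theta\bigl(kD\min\{k^{1-2/z}\eps^{-2},\eps^{-z}\}\bigr)\qquad\text{for } z\ge2,\ D\ge C_z\log(2/\eps)\text{ and small }\eps .
\]
These results leave two gaps. First, the lower bounds need $D$ to grow with $1/\eps$, so they do not determine the exponent of $\eps$ for metrics of bounded doubling dimension. Second, even for large $D$, the bounds differ by polylogarithmic factors. We close both gaps.

\subsection{Our Results}

Logarithms are to base two. The symbols $O,\Omega,\Theta,\lesssim,\gtrsim,\asymp$ hide factors that depend only on $z$, and never on $D$. Define
\begin{gather*}
s_0:=\bigl(D+\log\tfrac1\eps\bigr)\,\eps^{-\frac{2D}{D+2}},\\
s_1:=\Bigl(\bigl(D\log k+\log\tfrac1\eps\bigr)\,k^{1-2/z}\,\eps^{-2}\Bigr)^{\frac{D}{D+2}},\qquad
s_2:=\Bigl(D\,\eps^{-z}\log\tfrac1\eps\Bigr)^{\frac{D}{D+z}}.
\end{gather*}

\begin{theorem}\label{thm:main}
For every $z\ge1$ there is $\eps_z>0$ such that for all integers $k,D\ge1$ and all $0<\eps\le\eps_z$,
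\[
N(k,z,D,\eps)\asymp
\begin{cases}
k\,s_0 & \text{if } k,D\ge2 \text{ and } z<2,\\
k\,(s_0+\min\{s_1,s_2\}) & \text{if } k,D\ge2 \text{ and } z\ge2,\\
D\,\eps^{-2D/(D+2)} & \text{if } k=1,\\
k/\eps & \text{if } k\ge2 \text{ and } D=1.
\end{cases}
\]
The upper bounds hold for all $\eps\le1/2$. The lower bounds hold even if $P=X$, as in~\cite{HJLW18}, and even if the coreset may use negative weights.
\end{theorem}

In the first two cases the coreset is found in polynomial time (Theorem~\ref{thm:upper}). For the last two cases, which are treated in the appendices, we claim only existence. Here are some consequences for $k,D\ge2$.
\begin{itemize}
\item \textbf{Bounded dimension.} For fixed $D$ and $1\le z\le2$, the optimal size is of order $k\eps^{-2D/(D+2)}\log(1/\eps)$. The previous bound was $\tilde O(k\eps^{-2})$.
\item \textbf{No logarithms for $k$-median.} For $z<2$ we always have $N=O(kD\eps^{-2})$, and this is tight when $D\ge\log(1/\eps)$.
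\item \textbf{A necessary logarithm for $z\ge2$.} If $D\ge\log(1/\eps)$ and $\kappa:=\min\{k,\eps^{-z}\}$, then $N\asymp kD\eps^{-2}\kappa^{1-2/z}\log\kappa$. This identifies the factor hidden in the bound of~\cite{HHLX26}. It also shows that $k$-means needs asymptotically larger coresets than $k$-median.
\end{itemize}

\noindent\textbf{Normed Spaces.}
The upper bounds use only a covering estimate (Fact~\ref{fact:cover}), so they also hold in every $D$-dimensional normed space. In the plane they give $O(k\eps^{-1}\log(1/\eps))$ for $1\le z\le2$. For Euclidean $k$-median with $k\ge2$, this is within one logarithm of the $\Omega(k/\eps)$ lower bound of~\cite{HHHW23}.

\begin{remark}
The result of~\cite{HJLW18} also allows $0<z<1$. In that range $d^z$ is a metric of doubling dimension at most $\lceil1/z\rceil D$, so the $k$-median bound gives size $O(kD\eps^{-2})$. We do not determine the optimum for $z<1$.
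\end{remark}

\subsection{Overview of Our Techniques}

\noindent\textbf{Upper Bound.}
Independent sampling has error of order $1/\sqrt{\text{size}}$ even for a single query, so we use discrepancy instead. Fix an approximate solution $A$ and suppose that $n=sk$ weighted points remain. We split them into regions whose diameter is comparable to a local length scale. In a region with $m$ points we form triples of relative diameter $O(m^{-1/D})$. In each triple we move weight in a random direction, keeping its mass and its cost to $A$ fixed. This deletes a constant fraction of the points, and we repeat.

Coloring matched neighbors at random and iterating is a classical idea~\cite{MWW93}. Phillips~\cite{Phi13} used it to get the exponent $2D/(D+2)$ for kernel density estimates. Preserving both the mass and the cost to $A$ appears in~\cite{BCJ22,HHLX26}, and chaining was used for $(k,z)$-clustering coresets in~\cite{CLSS22}.

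The difficulty is that the error must be multiplicative and the regions occupy arbitrarily many scales. Sparse regions have wide triples. However, the cost to $A$ is preserved, so a solution $C$ creates error only where it differs from $A$. Each point of $A\cup C$ can cause a significant difference on only $O(1+\frac1D\log s)$ scales, on average. It meets $2^{O(D)}$ regions per scale, but H\"older's inequality raises this count to the power $2/D$, which makes it harmless. This gives $s_0$. Regions that are far from all centers of $C$ give $s_1$ and $s_2$.

\medskip\noindent\textbf{Lower Bound.}
We follow the scheme of~\cite{HLW24,HHLX26}. There are many distant copies of a gadget, a few of them are served from distance $R$, and the errors of opposite queries are subtracted. As in~\cite{HHLX26}, there are about $R^z$ centers in such a copy, and a center carries one free sign for each block of points. To get the exact bound we add three ingredients.
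\begin{enumerate}
\item We glue ultrametrics using small perturbations, which keeps the doubling constant at $2^D$.
\item We use the minimum of \emph{two} distances to multiply two sign patterns. This needs few candidate centers and leaves room for logarithmically many free signs.
\item We let one pair of centers act on several scales at once. This shows that the scale count in the upper bound is a real loss.
\end{enumerate}

\section{Related Work}

The construction of~\cite{HJLW18} uses the importance sampling framework of Feldman and Langberg~\cite{FL11}. The upper bounds of~\cite{CSS21,HHLX26} are also based on sampling, and are at least quadratic in $1/\eps$. For $z\ge2$, the explicit bound in~\cite{HHLX26} is $O(k^{2-2/z}\eps^{-2}(D\log(2/\eps)+\log 2k))$.

Subquadratic bounds were known in some Euclidean settings. Har-Peled and Kushal~\cite{HK07} gave $O(k/\eps)$ for $k$-median on the line. Huang, Huang, Huang and Wu~\cite{HHHW23} proved a matching lower bound for $k\ge2$. They also separated $k=1$ from $k=2$ on the line and applied discrepancy to the Euclidean $1$-median. Afshani and Schwiegelshohn~\cite{AS24} showed that the optimal size for $1$-median in $\R^D$ is $\tilde\Theta(\eps^{-D/(D+1)})$. By Theorem~\ref{thm:main}, general doubling metrics are polynomially harder. For Euclidean spaces of unrestricted dimension, see~\cite{CLSS22,HLW24,HHLX26}.

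\section{Preliminaries}

We write $B(x,\rho)$ for a closed ball, $[m]:=\{1,\dots,m\}$, and $\log_+:=\max\{0,\log\}$. In the upper bounds, a \emph{center set} is any nonempty subset of $X$ with at most $k$ points. For a weight function $\mu$ we put $\cost_\mu(C):=\sum_p\mu(p)d(p,C)^z$.

\subsection{Doubling Dimension and Coverings}

\begin{fact}\label{fact:cover}
Let $X$ have doubling dimension at most $D$, or be a $D$-dimensional normed space. Then every subset of a ball of radius $\rho$ can be partitioned into at most $\max\{1,(6\rho/r)^D\}$ sets of diameter at most $r$.
\end{fact}

\begin{proof}
We may assume $r<2\rho$. In the first case, halving the radius $\lceil\log(2\rho/r)\rceil$ times gives at most $(4\rho/r)^D$ sets. In the second case, the usual volume argument gives at most $(1+4\rho/r)^D$.
\end{proof}

\subsection{Random Signs and Chaining}

We use the following form of Dudley's chaining bound.

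\begin{lemma}\label{lem:chain}
Let $\mathcal V\subseteq\R^m$ consist of vectors of Euclidean norm at most $\beta$, and let $h\ge1$. Suppose that for each $j\ge1$, $\mathcal V$ is a union of at most $2^{hj}$ sets of diameter at most $\beta2^{-j}$. Let $\sigma\in\{\pm1\}^m$ be uniform and $u\ge0$. With probability at least $1-2^{-u}$,
\[
\sup_{V\in\mathcal V}|\ip\sigma V|\lesssim\beta\sqrt{h+u}.
\]
\end{lemma}

\begin{proof}
Let $V_j$ be a fixed representative of the level-$j$ set containing $V$, and let $V_0:=0$. Then $V=\sum_{j\ge1}(V_j-V_{j-1})$. The $j$-th term has norm at most $3\beta2^{-j}$ and takes at most $2^{2hj}$ values. By Hoeffding's inequality, except with probability $2^{-j-u}$, all these values have inner product with $\sigma$ at most $3\beta2^{-j}\sqrt{2(2hj+j+u+1)}$ in absolute value. Sum over $j$.
\end{proof}

\section{Warmup: Covering Weighted Distance Functions}

Let $P$ have $n=sk$ points, where $s\ge1$. Give each $p\in P$ an arbitrary \emph{scale} $\lambda(p)>0$. Put
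\[
x_p(C):=\frac{d(p,C)}{\lambda(p)},\qquad H(b):=\log s+D\log(2b),\qquad H:=H(1)=D+\log s .
\]
The next lemma plays the role of the probabilistic shattering dimension in~\cite{HJLW18}. Related coverings appear in~\cite{CSS21,HHLX26}, and the latter also records a smallest ball containing each center.

\begin{lemma}\label{lem:entropy}
Let $b\ge1$, let $j\ge1$ be an integer, and let $\eta:=2^{-j}s^{-1/D}$. The center sets can be partitioned into $2^{O(jkH(b))}$ classes such that any $C,C'$ in the same class satisfy
\[
\bigl|\min\{x_p(C),b\}-\min\{x_p(C'),b\}\bigr|\le\eta\qquad\text{for all }p\in P.
\]
\end{lemma}

\begin{proof}
Order $P$ by nondecreasing scale. Assign each $c\in X$ to the first $p$ with $d(c,p)\le b\lambda(p)$, if there is one. Split the points assigned to $p$ into at most $(6b/\eta)^D$ cells of diameter at most $\eta\lambda(p)$. The unassigned points form one more cell.

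Suppose $c,c'$ lie in one cell of $p$. For a point $p'$ before $p$, both $x_{p'}(c)$ and $x_{p'}(c')$ exceed $b$. For every other $p'$ we have $\lambda(p')\ge\lambda(p)$, so these two values differ by at most $\eta$. For unassigned points, all values exceed $b$.

It therefore suffices to classify $C$ by the set of cells it meets. There are at most $M:=2n(6b/\eta)^D$ cells. Hence there are at most $(eM/k)^k=(2es(6b/\eta)^D)^k$ classes.
\end{proof}

\section{Coreset Construction in Doubling Metrics}\label{sec:upper}

\begin{theorem}\label{thm:upper}
Let $k,D\ge2$ and $0<\eps\le1/2$. Put $\bar s:=s_0$ if $z<2$, and $\bar s:=s_0+\min\{s_1,s_2\}$ if $z\ge2$. There is an algorithm that outputs $O(k\bar s)$ weighted points of $P$, which form an $\eps$-coreset with probability at least $1-2^{-kD}$. It performs polynomially many real operations and queries distances only within $P$.
\end{theorem}

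\subsection{Preparations}\label{sec:prep}

We first compute a set $A\subseteq P$ of at most $k$ points such that $\cost(P,A)\lesssim\cost(P,C)$ for every center set $C$. Local search finds a constant-factor approximation with centers in $P$ in polynomial time~\cite{GT08}, and restricting the centers to $P$ loses a factor of at most $2^z$. If $\cost(P,A)=0$ we output $P$. Otherwise we give all points the same weight, normalized so that the cost of $A$ is $1$. This normalization is undone at the end.

The algorithm works in rounds, and $A$ stays fixed. We describe one round. Let $\mu$ be the current weights, with $\cost_\mu(A)=1$. From now on $P$ denotes their support, and $|P|=n=sk$ with $s\ge30$.

\medskip\noindent\textbf{Scales.}
Partition $P$ into clusters $P_a$, $a\in A$, by the nearest point of $A$. In this round, ignore the points of $A$ whose clusters are empty. Define $\Delta_a>0$ by
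\[
\mu(P_a)\,\Delta_a^z=\frac{|P_a|}{n}+\frac1k .
\]
For $p\in P_a$, let $\lambda(p)$ be the least integer power of two that is at least $\max\{d(p,a),\Delta_a\}$. Then $x_p(A)\le1$ and $\sum_p\mu(p)\lambda(p)^z\le3\cdot2^z$. Call $p$ \emph{light} if $\mu(p)\lambda(p)^z\le6\cdot2^z/n$. At least $n/2$ points are light.

\medskip\noindent\textbf{Regions.}
For each $\lambda$, choose a maximal set of light points of scale $\lambda$ with pairwise distances greater than $2\lambda$. Call them \emph{leaders}. Assign each light point to a leader of the same scale $\lambda$ within distance $2\lambda$. The points assigned to one leader form a \emph{region} $W$, with leader $p_W$, scale $\lambda_W$ and size $n_W$. We have:
\begin{itemize}
\item[(R1)] A ball of radius $\lambda$ contains at most one leader of scale $\lambda$.
\item[(R2)] A ball of radius $\lambda$ meets at most $9^D$ regions of scale $\lambda$.
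\end{itemize}
For (R2), the leaders in question lie in a ball of radius $3\lambda$, and we apply Fact~\ref{fact:cover} with $r=2\lambda$.

\medskip\noindent\textbf{Groups.}
From each region with $n_W\ge3$, extract $\lceil n_W/6\rceil$ disjoint \emph{triples}, always taking a remaining triple of least diameter. Each of them has diameter at most
\begin{equation}\label{eq:diam}
48\,n_W^{-1/D}\lambda_W .
\end{equation}
Indeed, Fact~\ref{fact:cover} splits $W$ into at most $\max\{1,n_W/4\}$ parts of this diameter. Before each extraction at least three points, and more than $n_W/2$ points, remain. So some part contains three of them.

Match the leaders of the regions with $n_W\le2$ arbitrarily into \emph{pairs}, leaving out at most one. Triples and pairs are called \emph{groups}. There are at least $n/12-1/2$ groups.

\medskip\noindent\textbf{Moving Weight.}
For each group $Q$, choose a nonzero vector $y_Q\in\R^Q$ such that
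\begin{equation}\label{eq:constraints}
\sum_{p\in Q}y_Q(p)\,d(p,A)^z=0,\qquad\text{and also}\quad\sum_{p\in Q}y_Q(p)=0\ \text{ if $Q$ is a triple.}
\end{equation}
This is possible because there are fewer equations than unknowns. Rescale so that $\max_p|y_Q(p)|/\mu(p)=1$.

Draw independent uniform signs $\sigma_Q$ and put $\mu^\pm:=\mu\pm\sum_Q\sigma_Qy_Q$. Both weight functions are nonnegative and give $A$ cost $1$. Each group loses a point in at least one of them. We keep the one with smaller support, which has at most $29n/30$ points. This completes the round.

\subsection{The Error of One Round}\label{sec:round}

For a center set $C$, define
\[
\Phi(C):=1+\cost_\mu(C),\qquad \hat y_Q(p):=y_Q(p)\lambda(p)^z .
\]
Grouped points are light, so $|\hat y_Q(p)|\lesssim1/n$. Up to sign, the round changes the cost of $C$ by
\[
E(C):=\sum_Q\sigma_Q\sum_{p\in Q}\hat y_Q(p)\,x_p(C)^z .
\]
We omit the argument $C$ when it is clear. Lemmas~\ref{lem:geometry}, \ref{lem:pairs} and~\ref{lem:tail} below hold for all $k,D\ge1$ and all choices of signs.

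Fix $C$, and treat $A$ and $C$ as disjoint labeled sets. Put $R_a:=d(a,C)/\Delta_a$ for $a\in A$, and $R_c:=2$ for $c\in C$. For a region $W$ put $R_W:=x_{p_W}(C)$, and call $W$ \emph{far} if $R_W>2$. Note that $|x_p-R_W|\le2$ for all $p\in W$.

A \emph{tag} is a pair $(v,\lambda)$, where $\lambda$ is a power of two, of one of two kinds:
\begin{itemize}
\item $v\in A$ and $\lambda\ge\Delta_v$. Its \emph{value} is $d(v,C)/\lambda$.
\item $v\in C$ and $\lambda\ge d(v,A)/2$. Its value is $d(v,A)/\lambda$.
\end{itemize}
For fixed $v$, the values are at most $R_v$, and they halve each time $\lambda$ doubles.

\begin{lemma}\label{lem:geometry}
The following hold.
\begin{enumerate}
\item $\sum_{v\in A\cup C}R_v^z\lesssim k\Phi$ and $\sum_{p\in P}x_p^z\lesssim n\Phi$.
\item $\sum_{W\text{ far}}R_W^z\lesssim k\Phi$. Moreover, $\sum_{W\text{ far}}n_W^{1-q/D}R_W^z\lesssim n\Phi s^{-q/D}$ for $0\le q\le D$.
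\item Every $p\in P$ has a tag $(v,\lambda(p))$ with $d(p,v)\le\lambda(p)$ whose value is at least $|x_p(C)-x_p(A)|$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $p\in P_a$ we have $d(a,C)^z\le2^z(d(p,a)^z+d(p,C)^z)$. Summing with weights $\mu$ gives
\[
\sum_a\Bigl(\frac{|P_a|}n+\frac1k\Bigr)R_a^z\le2^z\Phi .
\]
Since $x_p\le1+d(a,C)/\lambda(p)\le1+R_a$, item 1 follows.

If $W$ is far and $p_W\in P_a$, then $R_W\le2(R_W-1)\le2d(a,C)/\lambda_W$. By (R1), $P_a$ contains at most one leader of each scale, and these scales are at least $\Delta_a$. So the far regions with leader in $P_a$ contribute $O(R_a^z)$ to $\sum R_W^z$. This proves the first bound of item 2. The case $q=0$ of the second follows from item 1, as $R_W\le x_p+2$ on $W$. The general case follows from these two bounds by H\"older's inequality.

For item 3, let $p\in P_a$. If $d(p,C)\ge d(p,a)$, take $v=a$. Otherwise let $v$ be the point of $C$ nearest to $p$. Then $d(p,v)<d(p,a)\le\lambda(p)$, so $d(v,A)\le2\lambda(p)$. Also $d(p,A)-d(p,C)\le d(v,A)$.
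\end{proof}

Fix one such tag for each $p$, and let $\theta_p$ be its value.

\begin{lemma}[pairs]\label{lem:pairs}
The pairs contribute $O(\Phi/s)$ to $|E(C)|$.
\end{lemma}

\begin{proof}
By~\eqref{eq:constraints}, we may replace $x_p(C)^z$ by $x_p(C)^z-x_p(A)^z$. This is $O(\theta_p+\theta_p^z)$ in absolute value, because $x_p(A)\le1$. Paired points are leaders, so by (R1) they have distinct tags. Summing a geometric series for each $v$ bounds the contribution by $O(\frac1n\sum_v(R_v+R_v^z))=O(k\Phi/n)$.
\end{proof}

We split the contribution of the triples into layers. For $0\le b'\le b\le\infty$, let $\phi_{b',b}(x):=\min\{\max\{x,b'\},b\}^z$. Let $V^{b',b}(C)$ be the vector indexed by triples with entries
\[
V^{b',b}_Q(C):=\sum_{p\in Q}\hat y_Q(p)\,\phi_{b',b}(x_p(C)).
\]
The points of a triple share one scale, so $\sum_{p\in Q}\hat y_Q(p)=0$. Hence $V^{b'',b}=V^{b'',b'}+V^{b',b}$ for $b''\le b'\le b$. The triples contribute $\ip\sigma{V^{0,\infty}(C)}$ to $E(C)$.

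\begin{lemma}[near layer]\label{lem:near}
Let $D\ge2$, $T\ge1$ and $u\ge0$. With probability at least $1-2^{-u}$, all $C$ with $\Phi(C)\le T$ satisfy
\[
|\ip\sigma{V^{0,4}(C)}|\lesssim\sqrt T\,(H/s)^{1/D}\sqrt{(kH+u)/n}.
\]
\end{lemma}

\begin{proof}
Let $\theta_W:=\max_{p\in W}\theta_p$. The function $\phi_{0,4}$ is $O(1)$-Lipschitz. Using~\eqref{eq:diam} for the first bound below and $V^{0,4}(A)=0$ for the second, each triple $Q\subseteq W$ satisfies
\begin{equation}\label{eq:near}
|V^{0,4}_Q(C)|\lesssim\frac1n\min\{n_W^{-1/D},\theta_W\}.
\end{equation}
The number of tags of value greater than $s^{-1/D}$ is at most $\sum_v(1+\log_+R_v+\log s)\lesssim kTH$, by Lemma~\ref{lem:geometry}(1). By (R2), the number $K$ of regions with $\theta_W>s^{-1/D}$ is therefore $O(9^DkTH)$. H\"older's inequality gives
\[
n^2\|V^{0,4}(C)\|_2^2\lesssim ns^{-2/D}+\sum_{W:\,\theta_W>s^{-1/D}}n_W^{1-2/D}\le ns^{-2/D}+K^{2/D}n^{1-2/D}\lesssim nT(H/s)^{2/D}.
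\]
On each class of Lemma~\ref{lem:entropy} with $b=4$, the vectors $V^{0,4}$ have diameter $O(2^{-j}s^{-1/D}/\sqrt n)$. Apply Lemma~\ref{lem:chain} with $\beta\asymp\sqrt{T/n}\,(H/s)^{1/D}$ and $h\asymp kH$.
\end{proof}

Now let $b'\ge4$, and suppose that $V_Q^{b',b}\ne0$ for a triple $Q\subseteq W$. Then some $p\in Q$ has $x_p>b'$. So $W$ is far, $x_p\le2R_W$ on all of $W$, and $2R_W>b'$. By~\eqref{eq:diam},
\begin{equation}\label{eq:far}
|V_Q^{b',b}(C)|\lesssim\frac1n\,n_W^{-1/D}\min\{2R_W,b\}^{z-1}.
\end{equation}

\begin{lemma}[far layers]\label{lem:far}
Let $D\ge2$, $T\ge1$, $u\ge0$ and $4\le b'\le b<\infty$. Put $\Lambda:=\max\{(b')^{z-2},b^{z-2}\}$. With probability at least $1-2^{-u}$, all $C$ with $\Phi(C)\le T$ satisfy
\[
|\ip\sigma{V^{b',b}(C)}|\lesssim\sqrt{\Lambda T}\,s^{-1/D}\sqrt{(kH(b)+u)/n}.
\]
\end{lemma}

\begin{proof}
For $t>b'$ we have $\min\{t,b\}^{2z-2}\le\Lambda t^z$. By~\eqref{eq:far} and Lemma~\ref{lem:geometry}(2) with $q=2$,
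\[
\|V^{b',b}(C)\|_2^2\lesssim\frac{\Lambda}{n^2}\sum_{W\text{ far}}n_W^{1-2/D}R_W^z\lesssim\frac{\Lambda Ts^{-2/D}}n .
\]
Suppose $C,C'$ lie in one class of Lemma~\ref{lem:entropy} and $\Phi(C),\Phi(C')\le T$. Put $t_p:=\max\{x_p(C),x_p(C')\}$. The values $\phi_{b',b}(x_p(C))$ and $\phi_{b',b}(x_p(C'))$ are equal if $t_p\le b'$. Otherwise they differ by at most $z\eta\min\{t_p,b\}^{z-1}$. By Lemma~\ref{lem:geometry}(1),
\[
\|V^{b',b}(C)-V^{b',b}(C')\|_2^2\lesssim\frac{\eta^2\Lambda}{n^2}\sum_pt_p^z\lesssim4^{-j}\,\frac{\Lambda Ts^{-2/D}}n .
\]
Apply Lemma~\ref{lem:chain} with $h\asymp kH(b)$.
\end{proof}

\begin{lemma}[tail]\label{lem:tail}
For $b\ge4$ we have $\|V^{b,\infty}(C)\|_1\lesssim\Phi s^{-1/D}/b$. Moreover, there is a constant $c_z\ge4$ such that $V^{b,\infty}(C)=0$ whenever $b\ge c_z(k\Phi)^{1/z}$.
\end{lemma}

\begin{proof}
Only far regions with $2R_W>b$ contribute, and they have $R_W^{z-1}\le2R_W^z/b$. Use~\eqref{eq:far} and Lemma~\ref{lem:geometry}(2) with $q=1$. The second claim follows from $\sum_{W\text{ far}}R_W^z\lesssim k\Phi$.
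\end{proof}

\begin{proposition}\label{prop:round}
Let $D\ge2$ and fix any $R\ge1$. With probability at least $1-2^{-kD}/s$, every center set satisfies $|E(C)|\lesssim\err\cdot\Phi(C)$, where
\[
\err:=\Bigl(\frac Hs\Bigr)^{\frac12+\frac1D}+
\begin{cases}
0&\text{if }z<2,\\[2pt]
s^{-1/D}\Bigl(R^{z/2-1}\sqrt{H(R)/s}+R^{-1}\,\mathbf 1[R<k^{1/z}]\Bigr)&\text{if }z\ge2.
\end{cases}
\]
\end{proposition}

\begin{proof}
For each $T=2^i$, $i\ge0$, we bound a list of layers indexed by $j\ge0$. For layer $j$ we take $u:=kD+\log s+i+j+2$, so the failure probabilities sum to at most $2^{-kD}/s$. Given $C$, we use the $T$ with $\Phi(C)\le T<2\Phi(C)$.

The pairs contribute $O(T/s)$, which is $O(T(H/s)^{1/2+1/D})$ because $D\ge2$. Layer $0$ is $V^{0,4}$. By Lemma~\ref{lem:near} it contributes $O(\sqrt{T(1+i)}\,(H/s)^{1/2+1/D})$, and $1+i\le T$.

If $z<2$, we use the layers $V^{2^j,2^{j+1}}$ for $j\ge2$. For these, $\Lambda=2^{j(z-2)}$ and $H(2^{j+1})\lesssim jH$. By Lemma~\ref{lem:far}, together they contribute at most a constant times
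\[
\sqrt{T(1+i)}\;s^{-1/D}\sqrt{H/s}\;\sum_{j\ge2}2^{j(z/2-1)}\sqrt j\lesssim T(H/s)^{1/2+1/D}.
\]

If $z\ge2$, put $b:=c_zRT^{1/z}$ and let layer $1$ be $V^{4,b}$. Then $\Lambda=b^{z-2}$ and $H(b)\lesssim(1+i)H(R)$. By Lemma~\ref{lem:far}, this layer contributes at most a constant times
\[
T^{1-1/z}\sqrt{1+i}\;s^{-1/D}R^{z/2-1}\sqrt{H(R)/s},
\]
and $T^{1-1/z}\sqrt{1+i}\lesssim T$. By Lemma~\ref{lem:tail}, the remainder $V^{b,\infty}$ contributes $O(Ts^{-1/D}/R)$, and it vanishes if $R\ge k^{1/z}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:upper}}\label{sec:iterate}

We claim that whenever $s\ge\bar s$, a suitable choice of $R$ gives
\begin{equation}\label{eq:decay}
\err\lesssim\eps\,(\bar s/s)^{1/(4z)} .
\end{equation}

\noindent\textbf{The First Term.}
Write $s=ms_0$, so that $m\ge s/\bar s$. Then $H\lesssim(D+\log\frac1\eps)\log(2m)$. Hence $(H/s)^{1/2+1/D}\lesssim\eps\sqrt{\log(2m)/m}$.

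\medskip\noindent\textbf{The Second Term, when $s_1\le s_2$.}
Write $s=ms_1$ and take $R=k^{1/z}$. Then $H(R)\lesssim(D\log k+\log\frac1\eps)\log(2m)$. By the definition of $s_1$, the second term is $O(\eps\sqrt{\log(2m)/m})$.

\medskip\noindent\textbf{The Second Term, when $s_2<s_1$.}
Write $s=ms_2$, and put $\ell:=D\log\frac1\eps$ and $R_2:=(s_2/\ell)^{1/z}$. The definition of $s_2$ gives $s_2^{-1/D}/R_2=\eps$, so $R_2\le1/\eps$. It also gives $R_2^{D+z}=2^\ell/\ell\ge1$. Take $R:=m^{1/(2z)}R_2$. Then $H(R)\lesssim\ell\log(2m)$, so $R^zH(R)/s\lesssim\log(2m)/\sqrt m\lesssim1$. The second term is therefore $O(s^{-1/D}/R)=O(\eps m^{-1/(2z)})$. This proves~\eqref{eq:decay}.

\medskip\noindent\textbf{Concluding the Theorem.}
Run rounds as long as $s>\Gamma\bar s$, where $\Gamma\ge30$ is a large constant depending on $z$. The support shrinks by a factor $29/30$ in each round. So there are logarithmically many rounds, and along every execution
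\[
\sum_{\text{rounds}}\frac1s\le\frac{30}\Gamma\le1,\qquad
\sum_{\text{rounds}}(\bar s/s)^{1/(4z)}\lesssim\Gamma^{-1/(4z)} .
\]
Apply Proposition~\ref{prop:round} to each round, conditionally on the earlier ones. By the first inequality, all rounds succeed with probability at least $1-2^{-kD}$.

A successful round multiplies each $\Phi(C)$ by $1\pm O(\err)$. By~\eqref{eq:decay} and the second inequality, the total change in the cost of $C$ is $O(\eps\Gamma^{-1/(4z)})$ times the initial value of $\Phi(C)$. That value is at most a constant times the initial cost of $C$, by the choice of $A$. For large $\Gamma$ we obtain an $\eps$-coreset.\qed

\section{Lower Bounds}\label{sec:lower}

\begin{theorem}\label{thm:lower}
Let $k\ge2$, $D\ge1$ and $\eps\le\eps_z$. Then $N(k,z,D,\eps)\gtrsim k(s_0+\min\{s_1,s_2\})$. This holds even for $P=X$ and arbitrary real coreset weights.
\end{theorem}

\subsection{Preparations}

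\noindent\textbf{Ultrametrics.}
Let $U(m,\rho)$ consist of the lexicographically first $m$ words in $[2^D]^h$, where $h:=\lceil(\log m)/D\rceil$. Two distinct words whose longest common prefix has length $i$ are at distance $\rho2^{-i}$. This is an ultrametric of diameter at most $\rho$, in which distinct points are at distance at least $\rho m^{-1/D}$. Its doubling dimension is at most $D$: the words of a ball share a prefix, and we split them by the next letter.

If $m$ is even, call the words numbered $2i-1$ and $2i$ \emph{twins}. Twins differ only in their last letter, so they are equidistant from every other point.

We will also replace each point of $U(m,\rho)$ by a \emph{site}, which is a copy of $U(m',\rho m^{-1/D}/2)$ for some $m'$. Distances between different sites are inherited. The doubling dimension is still at most $D$. Indeed, a ball of radius less than $\rho m^{-1/D}$ lies in one site. For a larger ball, the original cover works, because its balls contain whole sites.

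\begin{lemma}[gluing]\label{lem:glue}
Let $U,U'$ be disjoint metric spaces, each of doubling dimension at most $D$ and diameter at most $M/2$. Choose distances $d(u,u')\in[M,2M]$ for $u\in U$ and $u'\in U'$ that are $1$-Lipschitz in each argument. Then $U\cup U'$ is a metric space of doubling dimension at most $D$.
\end{lemma}

\begin{proof}
In a triangle that meets both spaces, the two cross distances differ by at most the third side, and their sum exceeds it. A ball of radius less than $M$ is a ball of $U$ or of $U'$. Any other ball is covered by two balls of radius $M/2$.
\end{proof}

\noindent\textbf{Sign Vectors.}
We need a standard variant of Kashin's theorem~\cite{Kas77}.

\begin{lemma}\label{lem:signs}
For each $q\ge1$ there is a multiset $\calF\subseteq\{\pm1\}^q$ with $q\le|\calF|\lesssim q$ and the following property. For every $x\in\R^q$, at least $1/16$ of the members $f\in\calF$ satisfy $\ip fx\ge\|x\|_2/2$. Consequently, for independent uniform $f,f'\in\calF$ and every $q\times q$ matrix $x$,
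\[
\E\,|f^\top xf'|\ge\frac{2^{-10}}q\sum_{i,i'}|x_{ii'}| .
\]
\end{lemma}

\begin{proof}
For uniform $f\in\{\pm1\}^q$ we have $\E\ip fx^2=\|x\|_2^2$ and $\E\ip fx^4\le3\|x\|_2^4$. By the Paley--Zygmund inequality and symmetry, $\Pr[\ip fx\ge\|x\|_2/2]\ge3/32$. For a class of VC-dimension $v$, a random sample of size $O(v/\alpha^2)$ estimates the probabilities of all its sets within $\alpha$, with constant probability~\cite{LLS01}. Halfspaces in $\R^q$ have $v=q+1$, and we take $\alpha=1/32$. This gives $\calF$.

In particular, $\E_{f\in\calF}|\ip fx|\ge\|x\|_2/32$ for every vector $x$. For a matrix $x$ with columns $x_{i'}$, Jensen's inequality gives
\[
\E|f^\top xf'|\ge\tfrac1{32}\E\|x^\top f\|_2\ge\tfrac1{32}\bigl\|(\E|\ip f{x_{i'}}|)_{i'}\bigr\|_2\ge2^{-10}\Bigl(\sum_{i,i'}x_{ii'}^2\Bigr)^{1/2}.
\]
The Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\subsection{The Instance}\label{sec:instance}

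Let $G:=\lfloor k/2\rfloor$. Fix positive integers $J,L,b,q$ such that $J\le\lceil G/2\rceil$, $L$ divides $b$, and either $J=1$ or $L=1$. Put
\[
R:=J^{1/z},\qquad s:=Jbq^2 .
\]
Let $K$ be sufficiently large in terms of all other parameters. We first build one \emph{gadget}.

\medskip\noindent\textbf{Rings.}
The gadget has $s$ sites, labeled $(j,\beta,i,i')\in[J]\times[b]\times[q]\times[q]$. They are divided equally among rings $t=1,\dots,L$. Ring $t$ is $U(s/L,4^{t-1})$, with each point replaced by a site of $K_t:=\lceil K4^{-tz}\rceil$ points.

\medskip\noindent\textbf{Candidate Centers.}
Let $Y:=U(2J(2^b+1)|\calF|,R)$, with $\calF$ from Lemma~\ref{lem:signs}. Its pairs of twins are labeled as follows.
\begin{itemize}
\item There is a \emph{row pair} for each $(j,f,\omega)\in[J]\times\calF\times\{\pm1\}^b$.
\item There is a \emph{column pair} for each $(j,f')\in[J]\times\calF$.
\end{itemize}
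The two twins of a pair are indexed by $\pm1$. Each $c\in Y$ has a pattern $\xi_c$, a $\{0,1\}$-valued function on the sites. On the site $(j,\beta,i,i')$, twin $\alpha$ of the row pair $(j,f,\omega)$ has value $(1+\alpha\omega_\beta f_i)/2$. On the same site, twin $\alpha'$ of the column pair $(j,f')$ has value $(1+\alpha'f'_{i'})/2$. Pairs with a different index $j$ have value $1$ there.

\medskip\noindent\textbf{Distances.}
Put
\[
\delta:=\min\bigl\{(L/s)^{1/D},\ 4^{1-L}R\,|Y|^{-1/D}\bigr\}\le1 .
\]
Starting from $Y$, glue on the rings $t=1,\dots,L$ in order. A point $p$ of ring $t$ is at distance $4^tR$ from all earlier rings. For $c\in Y$ we set
\[
d(p,c):=4^tR+4^{t-1}\delta\,\xi_c(p).
\]
Lemma~\ref{lem:glue} applies with $M=4^tR$. The diameter conditions hold by induction. The new distances vary by at most $4^{t-1}\delta$, and they are constant on sites and on the union of the earlier rings. By the choice of $\delta$, the quantity $4^{t-1}\delta$ is at most the distance between two sites of ring $t$. It is also at most the distance from a point of $Y$ to any other earlier point. So the Lipschitz conditions hold.

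Finally, take $G$ gadgets and a padding set $Z:=U(k,1)$. Glue them one at a time, using constant cross distances that are at least twice the diameters involved and do not depend on $K$. The resulting space $X$ has doubling dimension at most $D$. Let $P:=X$.

\begin{proposition}\label{prop:lower}
If $X$ has an $\eps$-coreset with at most $Gs/4$ points and real weights, then $\eps\gtrsim\delta/(qR)$.
\end{proposition}

\begin{proof}
More than half of the gadgets contain at most $s/2$ coreset points. Declare $g:=\lceil G/(4J)\rceil$ of these \emph{active}.

\medskip\noindent\textbf{Four Solutions.}
In each active gadget and for each $j\in[J]$, we will choose a row pair $(j,f,\omega)$ and a column pair $(j,f')$. For $\alpha,\alpha'\in\{\pm1\}$, let $C^{\alpha\alpha'}$ consist of
\begin{itemize}
\item twin $\alpha$ of each chosen row pair and twin $\alpha'$ of each chosen column pair;
\item one fixed point of ring $1$ in each inactive gadget;
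\item a fixed subset of $Z$ that brings the number of centers to $k$.
\end{itemize}
The first two items use $G+g(2J-1)\le2G\le k$ centers. Indeed, if $g=1$ then $2J-1\le G$, and otherwise $g\le G/(2J)$.

Each site of an active gadget costs $O(KR^z)$. Each site of an inactive gadget costs $O(K)$, because $R=1$ or $L=1$. The cost of the sets $Y$ and $Z$ does not grow with $K$. Since $G\le4gJ=4gR^z$,
\begin{equation}\label{eq:lbcost}
\cost(X,C^{\alpha\alpha'})\lesssim gsKR^z .
\end{equation}

\noindent\textbf{A Mixed Difference.}
For a point $p$, put $\partial(p):=\sum_{\alpha,\alpha'}\alpha\alpha'\,d(p,C^{\alpha\alpha'})^z$.

Suppose that $p$ is not in a ring of an active gadget. Then $p$ is equidistant from the two twins of each chosen pair that does not contain $p$. So $d(p,C^{\alpha\alpha'})$ depends on at most one of $\alpha,\alpha'$, and $\partial(p)=0$.

Suppose instead that $p$ lies in an active gadget, in ring $t$ and site $(j,\beta,i,i')$. The minimum of two bits is their product, so
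\[
d(p,C^{\alpha\alpha'})=4^tR+4^{t-1}\delta\cdot\frac{(1+\alpha\omega_\beta f_i)(1+\alpha'f'_{i'})}4 .
\]
Hence $\partial(p)=\kappa_t\,\omega_\beta f_if'_{i'}$, where
\[
\kappa_t:=(4^tR+4^{t-1}\delta)^z-(4^tR)^z\ge4^{tz}R^{z-1}\delta/4 .
\]

\noindent\textbf{Choosing the Pairs.}
Fix an active gadget. For a site $(j,\beta,i,i')$ in ring $t$ with total coreset weight $w$, put $x^{j\beta}_{ii'}:=\kappa_t(w-K_t)$. At least $s/2$ sites contain no coreset point, and each of them has $|x^{j\beta}_{ii'}|\ge KR^{z-1}\delta/4$.

Let $\mathrm{Err}(C)$ be the coreset cost of $C$ minus its true cost. The gadget contributes $\sum_j\sum_\beta\omega_\beta\,f^\top x^{j\beta}f'$ to $\sum_{\alpha,\alpha'}\alpha\alpha'\,\mathrm{Err}(C^{\alpha\alpha'})$, where $f,f',\omega$ depend on $j$. For each $j$, choose $f,f'$ to maximize $\sum_\beta|f^\top x^{j\beta}f'|$. Then choose $\omega$ to make all terms nonnegative. By Lemma~\ref{lem:signs}, the contribution is at least
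\[
\frac{2^{-10}}q\sum_{j,\beta,i,i'}|x^{j\beta}_{ii'}|\gtrsim\frac{sKR^{z-1}\delta}q .
\]
So one of the four solutions has error $\Omega(gsKR^{z-1}\delta/q)$. Comparing with~\eqref{eq:lbcost} proves the proposition.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lower}}

By Proposition~\ref{prop:lower}, we have $N\gtrsim ks$ whenever $\eps$ is less than a small constant times $\delta/(qR)$. Note that $|Y|\lesssim J2^bq$. We make two choices of parameters.

\medskip\noindent\textbf{Many Rings.}
Take $J=1$, $L=1+\lfloor(\log q)/(3D)\rfloor$ and $b=LD$. Then
\[
(L/s)^{1/D}=(Dq^2)^{-1/D}\gtrsim q^{-2/D},\qquad
4^{1-L}|Y|^{-1/D}\gtrsim8^{1-L}q^{-1/D}\ge q^{-2/D}.
\]
So $\delta/(qR)\gtrsim q^{-(D+2)/D}$, and we may take $q=\lfloor c\,\eps^{-D/(D+2)}\rfloor$ for a small constant $c>0$. For $\eps\le\eps_z$ this gives $s=LDq^2\gtrsim(D+\log q)q^2\gtrsim s_0$.

\medskip\noindent\textbf{Distant Centers.}
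Take $L=1$ and $b=\lceil D\log(2R)+\log q\rceil$. Then $R|Y|^{-1/D}\gtrsim(Jq^2)^{-1/D}\ge s^{-1/D}$. Hence
\[
\frac\delta{qR}\gtrsim\gamma:=\frac{s^{-1/D}}{qR}.
\]
Let $J^*:=\lceil G/2\rceil\asymp k$, and let $(J,q)$ run through
\[
(1,1),(2,1),\dots,(J^*,1),(J^*,2),(J^*,3),\dots
\]
Along this sequence $\gamma$ starts at $D^{-1/D}\ge1/2$, tends to $0$, and changes by a bounded factor at each step. For $\eps\le\eps_z$ there is therefore a pair with $\gamma\asymp\eps$ for which $N\gtrsim ks$. For this pair,
\[
\log\tfrac1\eps\lesssim1+\tfrac1D\log s+\log(qR)\lesssim\log(2Jq),\qquad b\asymp D\log(2J)+\log q .
\]
If $q=1$, then $b\gtrsim D\log\frac1\eps$ and $s^{1+z/D}=b\gamma^{-z}$, so $s\gtrsim s_2$. If $J=J^*$, then $b\gtrsim D\log k+\log\frac1\eps$ and $s^{1+2/D}=bJ^{1-2/z}\gamma^{-2}$, so $s\gtrsim s_1$. In both cases $N\gtrsim k\min\{s_1,s_2\}$.\qed

\medskip
Theorems~\ref{thm:upper} and~\ref{thm:lower} prove the first two cases of Theorem~\ref{thm:main}. The appendices prove the other two.

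\appendix

\section{Proof of Theorem~\ref{thm:main} for $k=1$}

\subsection{Upper Bound}

We replace the random signs by a partial coloring. The following is the main lemma of Lovett and Meka~\cite{LM12}, with their parameter $\delta$ sent to zero by compactness.

\begin{theorem}[\cite{LM12}]\label{thm:lm}
Let $v_1,\dots,v_m\in\R^M$ and $c_1,\dots,c_m\ge0$ satisfy $\sum_ie^{-c_i^2/16}\le M/16$. Then there is $\sigma\in[-1,1]^M$, with at least $M/2$ coordinates equal to $\pm1$, such that $|\ip\sigma{v_i}|\le c_i\|v_i\|_2$ for all $i$.
\end{theorem}

Consider one round, with $A=\{a\}$ and $n$ larger than a suitable constant. Define scales and regions as in Section~\ref{sec:prep}. Let $\lambda_0$ be the least power of two that is at least $\Delta_a$. By (R1), there is at most one region of each scale $2^t\lambda_0$, $t\ge0$. Let $n_t$ be its size.

We choose the groups differently. For $t\le2\log n$, we take the triples of region $t$ if $n_t\ge2^{-t/4}n/100$, and we ignore the region otherwise. Fewer than $n/8$ points are ignored. The light points with $t>2\log n$ are paired arbitrarily. There are $M\ge n/20$ groups, and we define $y_Q$ as before.

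For a center $c$, put $\tau:=d(c,a)/\lambda_0$. By Lemma~\ref{lem:geometry}(1), $(1+\tau)^z\lesssim\Phi(c)$. A point $p$ of region $t$ has $|x_p(c)-x_p(a)|\le2^{-t}\tau$. So by~\eqref{eq:constraints}, the pairs contribute $O(n^{-2}\Phi)$ for any $\sigma\in[-1,1]^M$.

Say that $c$ is in \emph{shell} $u$ if $2^u\le1+\tau<2^{u+1}$. In that case define $V(c)\in\R^M$ by $V_Q(c):=2^{-uz}\sum_{p\in Q}\hat y_Q(p)x_p(c)^z$ on triples, and by $0$ on pairs. Put $r:=n^{-1/D}$. For a triple $Q$ in region $t$ and for $c,c'$ in shell $u$, inequality~\eqref{eq:diam} and the mean value theorem give
\begin{equation}\label{eq:one}
|V_Q(c)|\lesssim\frac{2^{-u}}n\min\{1,2^{t/4}r\},\qquad
|V_Q(c)-V_Q(c')|\lesssim\frac{2^{-u-t}}n\cdot\frac{d(c,c')}{\lambda_0}.
\end{equation}

Given $\eta>0$, we partition the centers into classes on which $V$ has $\ell_\infty$-diameter $O(\eta/n)$. We use~\eqref{eq:one} and Fact~\ref{fact:cover}.
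\begin{itemize}
\item All shells with $2^{-u}\le\eta$ together form one class.
\item Suppose $2^{-3u/4}r\le\eta<2^{-u}$. The entries with $t\le u$ are $O(\eta/n)$. For the others, cells of diameter $4^u\eta\lambda_0$ suffice. This takes at most $(12\cdot2^{-u}/\eta)^D$ cells.
\item At most $1+2\log_+(r/\eta)$ shells remain. Split each into at most $(12/\eta)^D$ cells of diameter $2^u\eta\lambda_0$.
\end{itemize}
In total there are at most $1+(12/\eta)^D(3+2\log_+(r/\eta))$ classes.

Use this partition with $\eta_j:=2^{16-j}r$ for $j=0,\dots,j^*$, where $\eta_{j^*}\le n^{-2}$. Level $0$ has at most $n/640\le M/32$ classes, and level $j\ge1$ has at most $n4^{jD}$. Pick a representative in each class.

We apply Theorem~\ref{thm:lm} to the following vectors. For each level-$0$ representative $c$, take $V(c)$ with threshold $0$. For each level-$j$ representative $c$ with $j\ge1$, take $V(c)-V(c')$ with threshold $K\sqrt{jD}$, where $c'$ represents the level-$(j-1)$ class of $c$. This difference has Euclidean norm $O(\eta_j/\sqrt n)$. The hypothesis of the theorem holds for a large absolute constant $K$.

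Following the representatives from level $j^*$ down to level $0$, we get for every $c\in X$
\[
|\ip\sigma{V(c)}|\lesssim n^{-2}+\sum_{j\ge1}\sqrt{jD}\,\frac{\eta_j}{\sqrt n}\lesssim\sqrt D\,n^{-1/2-1/D}.
\]
Thus $|E(c)|\lesssim\sqrt D\,n^{-1/2-1/D}\Phi(c)$. Also, one of $\mu^\pm$ loses at least $M/4\ge n/80$ points. Since $s=n$, inequality~\eqref{eq:decay} holds with $\bar s=D\eps^{-2D/(D+2)}$. The iteration of Section~\ref{sec:iterate} gives a coreset of size $O(\bar s)$.

\subsection{Lower Bound}

Take $\calF\subseteq\{\pm1\}^q$ from Lemma~\ref{lem:signs}. Start from $U(Dq,1)$ and replace each point by a site of $K$ points, where $K$ is large. Label the sites $(\beta,i)\in[D]\times[q]$.

Let $Y:=U(32D2^D|\calF|,1)$. Give each label $(f,\omega)\in\calF\times\{\pm1\}^D$ to $16D$ pairs of twins. Put $\delta:=|Y|^{-1/D}$, so that $q^{-1/D}\lesssim\delta\le(Dq)^{-1/D}$. Place twin $\alpha$ of a pair labeled $(f,\omega)$ at distance $4+\delta(1+\alpha\omega_\beta f_i)/2$ from the site $(\beta,i)$. By Lemma~\ref{lem:glue}, the resulting space $X=P$ has doubling dimension at most $D$.

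Suppose that $S$ is an $\eps$-coreset with at most $Dq/2$ points. Let $x^\beta_i$ be the coreset weight of the site $(\beta,i)$ minus $K$. Then $\sum_\beta\|x^\beta\|_2\ge\sum_\beta\|x^\beta\|_1/\sqrt q\ge KD\sqrt q/2$.

Call $f$ \emph{spoiled} if, for some $\omega$, all $16D$ pairs labeled $(f,\omega)$ meet $S$. At most $q/32\le|\calF|/32$ members are spoiled. So for each $\beta$, at least $1/32$ of the members are unspoiled and satisfy $\ip f{x^\beta}\ge\|x^\beta\|_2/2$. By averaging, some unspoiled $f$ has $\sum_\beta|\ip f{x^\beta}|\gtrsim KD\sqrt q$. Let $\omega_\beta\in\{\pm1\}$ be the sign of $\ip f{x^\beta}$, and take a pair $c^\pm$ labeled $(f,\omega)$ that avoids $S$.

The set $Y$ contributes equally to the true costs of $c^+$ and $c^-$, and equally to their coreset costs. So their signed errors differ by
\[
\bigl((4+\delta)^z-4^z\bigr)\sum_\beta|\ip f{x^\beta}|\gtrsim\delta KD\sqrt q .
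\]
Both true costs are $O(KDq)$, so $\eps\gtrsim q^{-1/2-1/D}$. This is a contradiction for $q=\lfloor c\,\eps^{-2D/(D+2)}\rfloor$ with $c>0$ small. Hence $N\gtrsim D\eps^{-2D/(D+2)}$.\qed

\section{Proof of Theorem~\ref{thm:main} for $D=1$ and $k\ge2$}

\subsection{Upper Bound}

We use the groups of Section~\ref{sec:prep}. By Lemmas~\ref{lem:pairs} and~\ref{lem:tail}, the pairs and the layer $V^{4,\infty}$ contribute $O(\Phi/s)$ for any signs. We will choose the signs, region by region, so that $|\ip\sigma{V^{0,4}(C)}|\lesssim1/s$ for all $C$. Then~\eqref{eq:decay} holds with $\bar s=1/\eps$, and the iteration of Section~\ref{sec:iterate} gives size $O(k/\eps)$.

Fix a region $W$ of size $m\ge3$ and scale $\lambda$. Let $E_W(C):=\sum_{Q\subseteq W}\sigma_QV_Q^{0,4}(C)$ and $B_W:=B(p_W,7\lambda)$. If $C$ misses $B(p_W,6\lambda)$, then $x_p>4$ on $W$, so $E_W(C)=0$. Consider the other center sets. For $v\in(A\cup C)\cap B_W$, put
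\[
\theta(v):=\frac{d(v,A)+d(v,C)}\lambda\le13 .
\]
We claim that the signs in $W$ can be chosen so that all these center sets satisfy
\begin{equation}\label{eq:dimone}
|E_W(C)|\lesssim\frac1n\sum_{v\in(A\cup C)\cap B_W}\theta(v)^{1/6}.
\end{equation}
This suffices. By Fact~\ref{fact:cover}, a point $v$ lies in $O(1)$ balls $B_W$ of each scale. Its terms are at most $13^{1/6}$ and decay geometrically with the scale. So the sum of~\eqref{eq:dimone} over all regions is $O(k/n)$.

To prove the claim, let $j$ be the number of points $v\in(A\cup C)\cap B_W$ with $\theta(v)>m^{-2}$.

Suppose $j=0$, and let $\theta^*:=\max_v\theta(v)\le m^{-2}$. The tags of the points of $W$ lie in $B_W$, so $\theta_W\le\theta^*$. By~\eqref{eq:near}, which does not use $D\ge2$, we have $|E_W(C)|\lesssim m\theta^*/n\le\sqrt{\theta^*}/n$ for any signs.

Now suppose $j\ge1$, and let
\[
C':=\{a\in A\cap B_W:\theta(a)\le m^{-2}\}\cup\{c\in C\cap B_W:\theta(c)>m^{-2}\}.
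\]
Each point of $C'$ is within $\lambda m^{-2}$ of $C$. Each point of $C\cap B(p_W,6\lambda)$ is within $\lambda m^{-2}$ of $C'$. Split $B_W$ into at most $42m^2$ cells of diameter at most $\lambda m^{-2}$. Call the set of cells that $C'$ meets the \emph{pattern} of $C$.

For two center sets with the same pattern, the values $\min\{x_p,4\}$ on $W$ differ by at most $3m^{-2}$. So their values of $E_W$ differ by $O(1/(mn))$. The set $C'$ arises from $A\cap B_W$ by at most $j$ insertions and deletions. Hence at most $(43m^2)^j$ patterns occur for a given $j$.

Fix one center set for each pattern. By~\eqref{eq:diam}, its vector $(V_Q^{0,4})_{Q\subseteq W}$ has norm $O(1/(n\sqrt m))$. By Hoeffding's inequality and a union bound over all $j\ge1$ and all patterns, some choice of signs gives, for all $C$ with $j\ge1$,
\[
|E_W(C)|\lesssim\frac1n\Bigl(\sqrt{\frac{j\log m}m}+\frac1m\Bigr)\lesssim\frac{j\,m^{-1/3}}n .
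\]
Each of the $j$ points has $\theta(v)^{1/6}>m^{-1/3}$. This proves~\eqref{eq:dimone}.

\subsection{Lower Bound}

We adapt the geometrically spaced instance of~\cite{HHHW23}. A gadget consists of sets $U_0,\dots,U_{2L}$. The set $U_0$ and the odd-numbered sets are single points. For $t\in[L]$ we let $U_{2t}:=U(\lceil K4^{-2tz}\rceil,1)$, where $K$ is large. The distance from $U_i$ to all earlier sets is $4^i$. Glue $G=\lfloor k/2\rfloor$ gadgets and a padding set $Z$ as in Section~\ref{sec:instance}. By Lemma~\ref{lem:glue}, the space $X=P$ has doubling dimension $1$.

Suppose that an $\eps$-coreset $S$ has fewer than $GL/2$ points. Then more than half of the gadgets have an index $t$ such that $U_{2t-1}\cup U_{2t}$ avoids $S$. In each such gadget, put the point of $U_{2t-1}$ in $C$ and a point of $U_{2t}$ in $C'$. Add to both sets the point $U_0$ of every gadget, and the same padding from $Z$.

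Every point outside the chosen sets $U_{2t-1}\cup U_{2t}$ is equidistant from $C$ and $C'$. So the two solutions have the same coreset cost. Their true costs are $O(GLK)$ and differ by $\Omega(GK)$. Thus $\eps\gtrsim1/L$. Taking $L=\lfloor c/\eps\rfloor$ with $c>0$ small gives $N\gtrsim k/\eps$.\qed

\end{document}
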